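# Exact membership in moment polytopes at nondegenerate points, and a barrier in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides exactly whether a point λ lies in the moment polytope of a unitary representation, such as the Kronecker polytope. Its running time is polynomial in the input size and in the inverse distance from λ to the walls of the Weyl chamber. There is no promise on the distance from λ to the boundary of the polytope. The algorithm also constructs a vector with moment ε-close to λ, at a cost polynomial in log(1/ε). With unit-cost arithmetic, the same holds for the Guillemin–Sjamaar polytopes of Borel orbit closures of tensors. In the other direction, we prove that polynomial identity testing reduces to the unrestricted membership problem for these orbit polytopes, to Brascamp–Lieb feasibility, and to null cone membership.

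## 1. Introduction

Let a compact connected group act unitarily on $V=\mathbb C^m$. Let $G$ be its complexification and $B$ a Borel subgroup. Guillemin and Sjamaar [GS], extending Atiyah, Mumford and Brion, proved that the moment image of every irreducible $B$-invariant subvariety $X\subseteq\mathbb P(V)$ meets the Weyl chamber in a rational polytope $\Delta(X)$. Put $\Delta(V)=\Delta(\mathbb P(V))$.

The convexity theorem leaves open how to tell which points belong to the polytope. For $V=\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_d}$ this is the one-body quantum marginal problem. For $d=3$ it is also the question of asymptotic positivity of Kronecker coefficients.

### Previous results

- Membership in $\Delta(V)$ is in NP ∩ coNP, by Bürgisser, Christandl, Mulmuley and Walter [BCMW]. They raise the question of a polynomial-time algorithm.
- Bürgisser, Franks, Garg, Oliveira, Walter and Wigderson [B18] solve the problem for tensors up to error ε, in randomized time polynomial in $1/\varepsilon$. They pose the dependence $\log(1/\varepsilon)$ as an open problem. Exact membership needs exponentially small ε. The recent methods of [DSW] are also polynomial in $1/\varepsilon$.
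- The high-precision methods of [B19, HNW] depend on an inverse weight margin or a diameter bound. For 3-tensors these are exponential [FR].
- Exact polynomial-time algorithms are known for special families, including tori, Horn's problem and moment cones of quivers (see [VW2]).
- Brascamp–Lieb feasibility is decidable in time polynomial in the common denominator of the exponents [GGOW]. Its complexity for binary exponents is posed as open in [GGOW, H].

### New results

Write $\mu_y(Z)=\langle y,Zy\rangle$ for $Z\in\mathfrak g$, and
$$\operatorname{gap}(\lambda)=\min_{\alpha>0}(\lambda,\alpha).$$
For tensors, λ is a tuple of spectra, and its gap is $1/d$ times the least difference of consecutive eigenvalues. Let $n\ge m+\dim G$ denote the input size, as specified in §2.

**Theorem A.** Given a representation $V$, a rational λ with $\operatorname{gap}(\lambda)>0$, and $\varepsilon\in(0,1)$, a deterministic Turing machine decides whether $\lambda\in\Delta(V)$ in time
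$$\operatorname{poly}\big(n,\ 1/\operatorname{gap}(\lambda),\ \log(1/\varepsilon)\big).$$
If the answer is no, it returns a rational separating inequality. If the answer is yes, it returns $v$ with $\big|\mu_v/\|v\|^2-\lambda\big|\le\varepsilon$.

The standard description of the Kronecker polytope (see [B18, §1.2]) gives the following consequence.

**Corollary.** Given three partitions $\lambda,\lambda',\lambda''$ of $k$, each with distinct parts, one can decide in deterministic time $\operatorname{poly}(k)$ whether the Kronecker coefficient $g(s\lambda,s\lambda',s\lambda'')$ is positive for some $s\ge1$.

For the next two theorems, the *tensor action* is that of $\prod_{j=1}^d\mathrm{GL}_{n_j}$ on $\mathbb C^{n_0}\otimes\dots\otimes\mathbb C^{n_d}$.

**Theorem B.** Let $v\neq0$ be a tensor with Gaussian integer entries, and let λ be a tuple of rational probability vectors with positive gap. Whether $\lambda\in\Delta(\overline{B[v]})$ can be decided deterministically with $\operatorname{poly}(n,1/\operatorname{gap}(\lambda),\log(1/\varepsilon))$ arithmetic operations and comparisons over $\mathbb Q$. If the answer is yes, the algorithm finds $b\in B$ with $\big|\mu_{bv}/\|bv\|^2-\lambda\big|\le\varepsilon$.

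Theorem B counts operations, and the rationals involved may be exponentially long. For inverse-polynomial gap it places the decision problem in $\mathrm P^{\mathrm{PosSLP}}$, by [ABKM].

**Theorem C.** Identity testing for arithmetic circuits over $\mathbb Z$ reduces in deterministic polynomial time to each of the following:

1. infeasibility of a Brascamp–Lieb datum with exponents in binary;
2. null cone membership for a product of general linear groups, with all weights having coordinates in $\{0,\pm1,\pm2\}$;
3. non-membership in $\Delta(\overline{B[v]})$ for the tensor action with $d=2$, with λ in binary.

By [KI], putting any of these three problems in P, or even in NP, would prove that NEXP ⊄ P/poly or that the permanent has no polynomial-size arithmetic circuits. Makam and Wigderson [MW] showed that the variety underlying symbolic determinant testing is not a null cone. Part 2 shows that the computational problem nevertheless reduces to null cone membership.

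**What remains open.** We do not decide membership in $\Delta(V)$ in polynomial time when λ is on, or superpolynomially close to, a wall of the chamber. This includes uniform marginals.

### Method

Near a point whose moment has inverse-polynomial gap, we use the unipotent radical of $B$ to set certain coordinates to zero. We then show that the remaining problem is comparable, within a polynomial factor, to a torus action. The comparison holds in every direction, including directions in which the torus orbit is exponentially thin. We can therefore take exponentially long steps in the torus, found by the ellipsoid method.

The separating inequalities we obtain are of the kind studied by Franz [F], Ressayre [R] and Vergne–Walter [VW1]. The comparison can be viewed as a quantitative relative of the Guillemin–Sternberg cross-section theorem.

## 2. Conventions and standard facts

Let $\mathfrak t$ be the real space of Hermitian elements of a Cartan subalgebra. The standard basis of $V$ is an orthonormal weight basis, with weights $\omega_1,\dots,\omega_m\in\mathfrak t^*$. For $A\subseteq[m]$, let $V_A$ be the coordinate subspace and $P_A=\operatorname{conv}\{\omega_i:i\in A\}$.

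Let $\mathfrak n$ be the sum of the *negative* root spaces, $N=\exp\mathfrak n$, and $B$ the corresponding Borel subgroup. This sign convention is opposite to that of [GS]. Elements of $\mathfrak t^*$ are extended by zero on root spaces.

Fix an invariant inner product on $\mathfrak g$, scaled so that $\|Zx\|\le|Z|\,\|x\|$ and all roots have length at most 2. Then $|[Z,Z']|=O(|Z||Z'|)$. For tensors take $|Z|^2=d\sum_j\|Z_j\|_F^2$. Throughout, $O(\cdot)$ and $\Omega(\cdot)$ hide only absolute constants.

We may assume that some $\mathbf 1\in\mathfrak t$ acts as the identity. Indeed, adjoining a factor $\mathbb C^*$ with weights in $\{0,1\}$ and doubling the inner product preserves the normalization and halves the gap.

**Input.** We are given the weights, the positive roots, λ and the Gram matrix of $\mathfrak t$ in rational coordinates. The size $n$ bounds their bit length, that of $v$ when present, and $m+\dim G$. We also need the matrices of an orthonormal basis of $\mathfrak n$, to $P$ bits, in time $\operatorname{poly}(n,P)$. These are immediate for tensor products and for exterior and symmetric powers.

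Call $y$ **balanced** if $\mu_y$ vanishes on $\mathfrak n$. Then $\mu_y$ vanishes on all root spaces, and $\mu_y=\sum|y_i|^2\omega_i\in\mathfrak t^*$. By definition, $\Delta(X)$ consists of the dominant $\mu_y$ with $y$ a balanced unit vector and $[y]\in X$.

By [GS, Theorem 2.1], a rational λ lies in $\Delta(X)$ if and only if some homogeneous polynomial $F$ of degree $k\ge1$, not identically zero on $X$, satisfies
$$F(ue^{\xi}y)=e^{k\lambda(\xi)}F(y)\qquad(u\in N,\ \xi\in\mathfrak t).\tag{1}$$
Also, $\Delta(V)=\Delta(\overline{B[v]})$ for all $v$ in a dense open set [GS, Corollary 2.5].

The next lemma is essentially in [F] and [GS, Theorem 2.3].

**Lemma 1.** A dominant rational λ lies in $\Delta(\overline{B[v]})$ if and only if $\lambda\in P_{\operatorname{supp}(uv)}$ for all $u\in N$.

*Proof.* Suppose $F$ satisfies (1) and $F(v)\ne0$. Then $F(uv)\neq0$, so some monomial of $F$ involves only $\operatorname{supp}(uv)$. Its weight is $k\lambda$, which proves necessity.

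Conversely, the polynomials in (1) are the restrictions of the invariant sections on $\mathbb P(V)\times G/P_\lambda$ to the fibre over the $B$-fixed point $o$ [GS, proof of Theorem 3.5]. Here $P_\lambda$ is the parabolic subgroup of λ. If they all vanish at $v$, then $([v],o)$ has a destabilizing one-parameter subgroup.

This subgroup remains destabilizing after conjugation by its associated parabolic. That parabolic shares a maximal torus with $B$, and maximal tori of $B$ are conjugate under $N$. Hence there are $u\in N$ and $\xi\in\mathfrak t$ with $\omega_i(\xi)>\lambda(\xi)$ for all $i\in\operatorname{supp}(uv)$. ∎

Each $P_A$ is defined by inequalities of polynomial bit length. So there is $\varepsilon_0=2^{-\operatorname{poly}(n)}$ such that, for the dominant input λ and for $X=\mathbb P(V)$ or $X=\overline{B[v]}$,
$$\operatorname{dist}(\lambda,\Delta(X))<\varepsilon_0\ \Longrightarrow\ \lambda\in\Delta(X).\tag{2}$$

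## 3. Comparison with a torus action

Fix a rational $\gamma\in(0,1]$, and put
$$M=m+\dim G,\qquad\delta=c\gamma/M,$$
where $c>0$ is a sufficiently small absolute constant.

For $x\in V$ and $Z\in\mathfrak g$, direct expansion gives
$$q_x(Z):=\frac{d^2}{ds^2}\Big|_{0}\|e^{sZ}x\|^2=2\|Zx\|^2+2\operatorname{Re}\langle x,Z^2x\rangle=\|(Z+Z^*)x\|^2+\mu_x([Z^*,Z]).$$
If $Y\in\mathfrak n$ has coefficients $Y_\alpha$ in a basis of unit root vectors, then for $\lambda\in\mathfrak t^*$,
$$\lambda([Y^*,Y])=\sum_{\alpha>0}|Y_\alpha|^2(\lambda,\alpha)\ge\operatorname{gap}(\lambda)|Y|^2.\tag{3}$$

Suppose that $y$ is balanced, $\|y\|\le2$ and $\operatorname{gap}(\mu_y)\ge\gamma/2$. For $\xi\in\mathfrak t$ and $Y\in\mathfrak n$, the functional $\mu_y$ kills $[\xi,Y]$ and $[Y^*,\xi]$. Therefore
$$q_y(\xi+Y)\ge\|(2\xi+Y+Y^*)y\|^2+\tfrac\gamma2|Y|^2.$$
Since $2\|\xi y\|\le\|(2\xi+Y+Y^*)y\|+4|Y|$, we obtain
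$$q_y(\xi+Y)\ge\Omega(\gamma)\,\|\xi y\|^2.\tag{4}$$
It is essential that (4) has no error term proportional to $|\xi|$.

**Lemma 2 (balancing).** Suppose $\|z\|\le3/2$ and $|\mu_z-\lambda|\le\delta^2$ for some λ with gap at least γ. For $\|x-z\|\le\delta^2$, the function $E_x(Y)=\|e^Yx\|^2$ has a unique critical point $Y(x)$ in the ball $\{Y\in\mathfrak n:|Y|\le\delta\}$. This point minimizes $E_x$ on the ball, and $|Y(x)|=O(|\mu_x-\lambda|/\gamma)$.

The vector $\pi(x)=e^{Y(x)}x$ is balanced. The maps $Y(\cdot)$ and π are smooth and $\delta^{-1}$-Lipschitz. They can be computed to $P$ bits in time $\operatorname{poly}(n,1/\gamma,P)$ from approximations to $x$.

*Proof.* The derivatives of $(x,Y)\mapsto E_x(Y)$ of order at most three have norm $O(1)$, and $|\mu_x-\lambda|=O(\delta^2)$. At $Y=0$ the gradient is $O(|\mu_x-\lambda|)$. By (3), the Hessian there is at least $\gamma-O(\delta^2)$. Hence the Hessian is at least $\gamma/2$ throughout the ball.

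The minimizer therefore has norm $O(|\mu_x-\lambda|/\gamma)<\delta/2$, and it is the only critical point. By the implicit function theorem it is smooth in $x$, with derivative $O(1/\gamma)$.

Since $\exp:\mathfrak n\to N$ is a diffeomorphism, criticality says that $\operatorname{Re}\mu_{\pi(x)}$ vanishes on the complex space $\mathfrak n$. So $\pi(x)$ is balanced. Projected gradient descent on the ball converges geometrically, with condition number $O(1/\gamma)$. ∎

### The chart at a balanced point

Fix a balanced $y_0$ with $\|y_0\|\le3/2$ and $\operatorname{gap}(\mu_{y_0})\ge\gamma$. By (3),
$$\|Yy_0\|^2=\|Y^*y_0\|^2+\mu_{y_0}([Y^*,Y])\ge\gamma|Y|^2\qquad(Y\in\mathfrak n).$$
We can therefore compute a set $C\subseteq[m]$ of size $\dim\mathfrak n$ with
$$\|(Yy_0)_C\|\ge\delta|Y|\qquad(Y\in\mathfrak n).\tag{5}$$

To do so, approximate the matrix of $Y\mapsto Yy_0$ within $\delta^2$ by a Gaussian rational matrix. Start with any nonsingular maximal minor, and exchange a row whenever this more than doubles the modulus of the determinant. This stops after polynomially many exchanges. By Cramer's rule, every row is then a combination of the chosen rows with coefficients of modulus at most 2. The chosen submatrix thus has least singular value at least $\sqrt\gamma/(4M)\ge2\delta$, which gives (5).

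Choose $C'\subseteq C$ such that
$$|(y_0)_i|\le2\delta^5\ \text{ on } C',\qquad|(y_0)_i|\ge\delta^5\ \text{ on } C\setminus C'.$$
Approximations to $y_0$ suffice for this choice. Put $A=[m]\setminus C'$.

**Lemma 3 (chart).** For $\|y-y_0\|\le\delta^9$, the system
$$(e^Yy)_i=0\quad(i\in C'),\qquad(e^Yy)_i=y_i\quad(i\in C\setminus C')\tag{6}$$
has a unique solution $Y\in\mathfrak n$ with $|Y|\le\delta^3$. Newton's method started at 0 converges to it quadratically.

Put $\sigma(y)=e^Yy\in V_A$ and $x_0=\sigma(y_0)$. Then
$$\|\sigma(y)-x_0\|\le\delta^7,\qquad\pi(x_0)=y_0,\qquad\Delta(V)\subseteq P_A.$$

*Proof.* The system is square. Its residual at 0 is $O(\sqrt M\delta^5)$. By (5), its Jacobian at 0 has inverse of norm at most $2/\delta$. Its second derivative is $O(1)$.

The Newton–Kantorovich theorem gives a solution of norm $O(\sqrt M\delta^4)\le\delta^3$, unique in that ball, together with quadratic convergence. The inverse Jacobian is $O(1/\delta)$ throughout the ball, so σ is $O(1/\delta)$-Lipschitz. This gives the first estimate.

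If $x_0=e^Yy_0$, then $-Y$ is critical for $E_{x_0}$, so $\pi(x_0)=y_0$. Finally, $NV_A$ contains an open set, and hence a generic vector. Lemma 1 gives $\Delta(V)\subseteq P_A$. ∎

**Proposition 4 (comparison).** For $x\in V_A$, put $\varphi(\xi)=\|\pi(e^{\xi/2}x)\|^2$ on the set of $\xi\in\mathfrak t$ with $\|e^{\xi/2}x-x_0\|<3\delta^7$. There,
$$\nabla\varphi(\xi)=\mu_{\pi(e^{\xi/2}x)},\qquad \delta^{13}\,\nabla^2\|e^{\xi/2}x\|^2\ \preceq\ \nabla^2\varphi(\xi)\ \preceq\ O(1/\delta).$$

*Proof.* Put $x'=e^{\xi/2}x\in V_A$ and $y=\pi(x')$. By Lemma 2, $\|y-y_0\|\le3\delta^6$. Consequently $\operatorname{gap}(\mu_y)\ge\gamma/2$, and $|y_i|\ge\delta^5/2$ on $C\setminus C'$. Also $x'=uy$ for some $u\in N$ with $\|u-1\|=O(\delta^3)$.

We first prove that
$$\|\zeta x'\|=O(\delta^{-6})\,\|\zeta y\|\qquad\text{for every }\zeta\in\mathfrak t.\tag{7}$$
Write $u^{-1}\zeta u=\zeta+Y$ with $Y\in\mathfrak n$, so that
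$$\zeta x'=u\zeta y+uYy.\tag{8}$$
On $C'$ the coordinates of $\zeta x'$ vanish. On $C\setminus C'$ we have $|\omega_i(\zeta)x'_i|\le4\delta^{-5}|\omega_i(\zeta)y_i|$. Hence $\|(\zeta x')_C\|\le4\delta^{-5}\|\zeta y\|$.

By (5), $\|(uYy)_C\|\ge\delta|Y|/2$. Restricting (8) to $C$ therefore gives $|Y|=O(\delta^{-6})\|\zeta y\|$. Substituting this back into (8) proves (7).

Now let $y(s)=\pi(e^{s\zeta/2}x')$. This is a smooth curve in $Ne^{s\zeta/2}$ applied to $x'$, so $\dot y(s)=Z(s)y(s)$ with $Z(s)\in\zeta/2+\mathfrak n$. Every $y(s)$ is balanced, so
$$\frac d{ds}\|y(s)\|^2=\langle y(s),\zeta y(s)\rangle=2\operatorname{Re}\langle y(s),Z(0)y(s)\rangle .$$
The first equality gives the gradient. Differentiating the last expression at $s=0$ gives $q_y(Z(0))$. By (4) and (7),
$$\nabla^2\varphi(\xi)[\zeta,\zeta]=q_y(Z(0))\ge\Omega(\gamma\delta^{12})\|\zeta x'\|^2\ge\delta^{13}\|\zeta x'\|^2.$$
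This is the lower bound. The upper bound follows from the gradient formula and the Lipschitz bound on π. ∎

## 4. One long step

Put $\kappa=\delta^{30}$. Fix $0<\eta\le\delta^{10}$, and let $R=\eta^{-4}$.

Let $x\in V_A$ satisfy $\|x-x_0\|\le\delta^7$. Assume we have *access to $x$* in the following sense: for $|a|\le2R$, we can compute $e^{a/2}x_i$ to a requested number of bits, or report that its modulus exceeds 3. Let $\nu\in\mathfrak t^*$ satisfy $|\nu|\le4$ and be computable to any precision. Put $g(\xi)=\varphi(\xi)-\nu(\xi)$.

**Lemma 5.** In time $\operatorname{poly}(n,1/\gamma,\log(1/\eta))$, counting these requests, we can find ξ in a convex set $D\ni0$ such that
$$\text{(i) }\ g(\xi)\le g(0)-\kappa\qquad\text{or}\qquad\text{(ii) }\ |\nabla\varphi(\xi)-\nu|\le\eta.$$
All points $\xi\in D$ satisfy $|\xi|\le R$ and $\|e^{\xi/2}x-x\|\le\delta^7$.

*Proof.* The function $a\mapsto|e^{a/2}-1||x_i|$ is monotone on each side of 0, and has slope $O(1)$ wherever its value is at most 1. By bisection, find rational intervals $I_i\subseteq[-2R,2R]$ such that, for $|a|\le2R$,
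$$|e^{a/2}-1||x_i|\le\delta^8/2\ \Longrightarrow\ a\in I_i\ \Longrightarrow\ |e^{a/2}-1||x_i|\le\delta^8.$$
Let
$$D=\{\xi:\ |\xi|\le R,\ \omega_i(\xi)\in I_i\text{ for all }i\}.$$
This set has the stated properties, and it contains a ball of radius $\Omega(\delta^8)$ about 0.

By Proposition 4 and Lemma 2, $g$ is convex, $O(1)$-Lipschitz and efficiently computable on the $\delta^8$-neighbourhood of $D$. The ellipsoid method [GLS, §4.3] therefore finds $\xi\in D$ with
$$g(\xi)\le\min_Dg+\eta^4.\tag{9}$$
Its running time depends on $R$ and the accuracy only through their logarithms.

Suppose that (i) fails. Midpoint convexity of $g(\xi)-\delta^{13}\|e^{\xi/2}x\|^2$, together with (9), gives
$$\delta^{13}\|e^{\xi/2}x-x\|^2\le g(0)+g(\xi)-2g(\xi/2)\le g(0)-g(\xi)+2\eta^4\le2\kappa.$$
Hence $\|e^{\xi/2}x-x\|\le\delta^8/4$. Every point within distance $\eta^2$ of ξ therefore satisfies the interval constraints.

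Suppose that (ii) also fails, and let $\xi'=\xi-\eta^2\nabla g(\xi)/|\nabla g(\xi)|$. Then
$$g(\xi')\le g(\xi)-\eta^3+O(\eta^4/\delta)\le g(\xi)-\eta^3/2.$$
The point $(1-\eta^4)\xi'$ lies in $D$. By convexity, its value is at most $g(\xi)-\eta^3/4+\eta^4\kappa$. This contradicts (9). ∎

## 5. Proof of Theorem A

**A starting point.** Use linear programming to write $\lambda=\sum p_i\omega_i$ with $p$ a probability vector. If this is impossible, reject and return a separating inequality.

Let $G\times\mathbb C^*$ act on
$$V'=V\oplus(V\otimes\mathbb C^m).$$
Here $G$ acts trivially on $\mathbb C^m$, and $\mathbb C^*$ has weights 0 and 1 on the two summands. The last coordinate of the moment is the squared norm of the second component. Thus $\lambda\in\Delta(V)$ if and only if $\lambda^*:=(\lambda,0)\in\Delta(V')$.

The vector $\sum\sqrt{p_i}\,e_i\otimes e_i$ in the second summand is balanced, with moment $(\lambda,1)$. We follow the segment from $(\lambda,1)$ to $\lambda^*$, along which the gap is constant.

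**Parameters.** Apply §§2–4 to $V'$, with $\gamma=\min(1,\operatorname{gap}(\lambda^*)/2)$. Let $\varepsilon'$ be a small constant times $\min(\varepsilon,\varepsilon_0)/(1+|\mathbf 1|)$. Choose $\eta\le\delta^{10}$ and a rational $t$ with
$$\frac\kappa2\le t\,\big(6+4\log(1/\eta)\big)\le\kappa,\qquad\eta/t\le\delta^2\varepsilon'.$$
This is possible with $\log(1/\eta)=O(\log(1/(\delta\varepsilon')))$.

**One round.** Given the current balanced vector $y_0$, compute its chart $A$. If $\lambda^*\notin P_A$, reject. This is correct by Lemma 3. An inequality separating $\lambda^*$ from $P_A$, restricted to last coordinate zero, separates λ from $\Delta(V)$.

Otherwise choose a Gaussian rational $x\in V'_A$ with
$$\|x-x_0\|\le\delta\eta,\qquad|x_i|\ge\eta^2\quad(i\in A).$$
Apply Lemma 5 with $\nu=(1-t)\nabla\varphi(0)+t\lambda^*$.

We claim that alternative (i) cannot occur. For $\xi\in D$ and $i\in A$ we have $e^{\omega_i(\xi)}\eta^4\le4$. Since $\lambda^*\in P_A$, it follows that $\lambda^*(\xi)\le\log4+4\log(1/\eta)$. Convexity of φ now gives
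$$\begin{aligned}g(\xi)-g(0)&=(1-t)\big[\varphi(\xi)-\varphi(0)-\nabla\varphi(0)(\xi)\big]+t\big[\varphi(\xi)-\varphi(0)-\lambda^*(\xi)\big]\\&\ge-t\big(4+\log4+4\log(1/\eta)\big)>-\kappa.\end{aligned}$$
So (ii) holds.

Round $e^{\xi/2}x$ within $\delta\eta$ to a Gaussian rational vector $z$. The next balanced vector is $y_1=\pi(z)$. We store only $z$, since Lemma 2 supplies $y_1$ to any precision needed later. Bit lengths therefore do not grow from round to round. By (ii) and the Lipschitz bound on π,
$$\big|\mu_{y_1}-\big((1-t)\mu_{y_0}+t\lambda^*\big)\big|=O(\eta).$$

**Termination.** By induction, after $j$ rounds the current vector $y$ satisfies
$$\big|\mu_y-(\lambda,(1-t)^j)\big|=O(\eta/t)\le\delta\varepsilon'.$$
In particular its gap is at least γ, and $\|y\|^2=\mu_y(\mathbf 1)$ is close to 1. So the hypotheses of §3 persist.

After $\lceil t^{-1}\log(1/\varepsilon')\rceil$ rounds without rejection, $|\mu_y-\lambda^*|\le2\varepsilon'$. The point $\mu_y/\|y\|^2\in\Delta(V')$ is then at distance less than $\varepsilon_0$ from $\lambda^*$. By (2), $\lambda\in\Delta(V)$.

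The second component of $y$ has squared norm $O(\varepsilon')$. A rational approximation to the first component is therefore the required vector $v$. The number of rounds and the cost of each are $\operatorname{poly}(n,1/\gamma,\log(1/\varepsilon))$. ∎

**Remark.** For tensors and an arbitrary tuple of spectra λ, start instead from $(\lambda^0,1)$, where $\lambda^0$ has gap $1/\operatorname{poly}(n)$. The point $(1-s)\lambda+s\lambda^0$ has gap at least $s\operatorname{gap}(\lambda^0)$. Stopping at $s=\varepsilon/\operatorname{poly}(n)$ either separates λ from $\Delta(V)$ or produces marginals ε-close to λ. This takes deterministic time $\operatorname{poly}(n,1/\varepsilon)$, and so derandomizes the quantum marginal algorithm of [B18].

## 6. Proof of Theorem B

For $b=ue^{\xi/2}$ with $u\in N$ and $\xi\in\mathfrak t$, define
$$f(b)=\|bv\|^2-\lambda(\xi).$$

**A lower bound.** This argument follows [B18]. Suppose $\lambda\in\Delta(\overline{B[v]})$. By Schur–Weyl duality, the polynomials satisfying (1) are spanned by contractions of $y^{\otimes k}$ with coordinate functionals in the zeroth factor and forms $e_1^*\wedge\dots\wedge e_r^*$ in the other factors. As multilinear forms, these have coefficients $0,\pm1$.

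Some such $F$ therefore satisfies $|F(v)|\ge1$ and $|F(y)|\le(\sqrt m\|y\|)^k$. By (1), $e^{\lambda(\xi)}\le m\|bv\|^2$. Hence
$$f(b)\ge1-\log m\qquad\text{for all }b.\tag{10}$$
Rescaling $v$ to unit norm gives the starting value $1+\log\|v\|^2$.

It suffices to describe a round that either finishes successfully or decreases $f$ by $\kappa/2$. After $O(\kappa^{-1}(1+\log(m\|v\|^2)))$ decreasing rounds, (10) fails and we reject.

Put $\gamma=\min(1,\operatorname{gap}(\lambda)/2)$. Take $\eta\le\delta^{10}$ smaller than a small constant times $\min(\varepsilon,\varepsilon_0)/(1+|\mathbf 1|)$. We keep $b$ and $y=bv$ exactly, with Gaussian rational entries. Each round begins by rescaling $y$ to nearly unit norm. Exact rescaling cannot increase $f$, and all approximations in a round are chosen to cost at most $\kappa/2$ in total.

**Case 1: $|\mu_y-\lambda|>\delta^3$.** Every Hermitian $H\in\mathfrak g$ equals $(Z+Z^*)/2$ for some $Z\in\mathfrak t+\mathfrak n$ with $|Z|\le\sqrt2|H|$. Also, for $|Z|\le1$,
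$$f(e^Zb)-f(b)=2\operatorname{Re}(\mu_y-\lambda)(Z)+O(|Z|^2).$$
So a gradient step decreases $f$ by $\Omega(\delta^6)\ge\kappa$.

**Case 2: $|\mu_y-\lambda|\le\delta^3$.** By Lemma 2, $y_0=\pi(y)$ is within $\delta^2$ of $y$, has gap at least γ, and satisfies $\|y_0\|\le\|y\|$. Compute its chart. Choose a Gaussian rational $Y\in\mathfrak n$ within $\delta^{10}$ of $Y(y)$, and put
$$y'=e^Yy,\qquad x=\sigma(y').$$
Then $x\in V_A\cap Ny$ and $\|x-x_0\|\le\delta^7$. Moreover $x=e^{Y'}y_0$ with $|Y'|=O(\delta^3)$, so $\pi(x)=y_0$.

Apply Lemma 5 with $\nu=\lambda$. Write $\pi(e^{\xi/2}x)=b'v$, where $b'$ is the product of the group elements just used. Then
$$f(b')-f(b)=g(\xi)-\|y\|^2\le g(\xi)-g(0).$$
Compute $|\mu_{b'v}-\lambda|$ within η.

- If the computed value exceeds $2\eta$, then (i) holds, and $f$ has decreased by κ.
- Otherwise $|\mu_{b'v}-\lambda|\le3\eta$. Since $b'v$ is balanced with dominant moment, (2) gives $\lambda\in\Delta(\overline{B[v]})$. A rational approximation to $b'$ is the required output.

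**Access to $x$.** The vector $x$ is defined by the polynomial system (6), whose coefficients we hold exactly. By quadratic convergence, $O(\log(R+P))$ Newton steps give a rational $\hat u\in N$ with
$$\|\hat uy'-x\|\le e^{-R}2^{-P}.$$
For $|a|\le2R$, repeated squaring computes $e^{a/2}$ to relative error $2^{-P}$ in $\operatorname{poly}(\log R,P)$ operations. This provides the access required by Lemma 5.

The same computations give the rational update of $b$. Apply $e^Y$, then $\hat u$, then a diagonal approximation to $e^{\xi/2}$ with small relative error, and finally an approximation to the balancing element. By Lemma 2, polynomially large $P$ suffices for all the accuracies required. ∎

## 7. Proof of Theorem C

Identity testing for circuits over $\mathbb Z$ is polynomial-time equivalent to the following problem [ABKM]. We are given a program $a_0=1,a_1,\dots,a_r$, in which each term is the sum, difference or product of two earlier terms. We must decide whether $a_r=0$.

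We simulate the program by linear relations, in the spirit of von Staudt. A number $a$ is represented by the line $\ell(a)=\operatorname{span}(1,a)$. Steps 1 and 2 work over both $\mathbb R$ and $\mathbb C$.

### Step 1: a quiver representation

We build spaces $W_k$, called nodes, with linear arrows between them and integer weights $\theta_k$. A *subrepresentation* is a family of subspaces $U_k\subseteq W_k$ preserved by the arrows. Its weight is $\theta(U)=\sum\theta_k\dim U_k$.

Start with a plane $W_0$ and lines $W_+$ and $W_-$. Add these arrows:

- $W_+\to W_0$, sending 1 to $(1,1)$;
- both coordinate projections $W_0\to W_+$;
- both coordinate inclusions $W_-\to W_0$;
- $W_0\to W_-$, sending $(x,y)$ to $x-y$.

The subrepresentations $(U_+,U_0,U_-)$ of this initial part are exactly
$$(0,0,0),\qquad(W_+,\ell(1),0),\qquad(W_+,W_0,W_-).$$
Call these the empty, middle and full states. The plane $W_0$ represents $a_0$.

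For each instruction, add a 3-dimensional node and then a plane for the result. The 3-dimensional node has arrows to the two operand planes and to the result plane. They send $(x,y,z)$ to the following vectors.

| Operation | First operand | Second operand | Result |
|---|---|---|---|
| product | $(x,y)$ | $(y,z)$ | $(x,z)$ |
| sum or difference | $(x,y)$ | $(x,z)$ | $(x,y\pm z)$ |

Finally add a line, with the arrow $x\mapsto(x,0)$ to the plane of $a_r$.

Number the added nodes $1,\dots,q$ in order of creation. Put $\theta_k=4^{q-k}$ on the result planes and $\theta_k=-4^{q-k}$ on the other added nodes.

Given the earlier subspaces, a result plane is constrained only to contain an image. Each other node is constrained only to lie in an intersection of preimages. So every valid partial choice extends to a subrepresentation. Since $4^{q-k}>3\sum_{j>k}4^{q-j}$, the minimum of θ for a fixed initial state is attained greedily. We take the image at each result plane and the whole intersection at each other node.

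In the empty state all greedy subspaces are zero. In the full state they are all full. In the middle state, the plane of $a_i$ receives $\ell(a_i)$ and every 3-dimensional node receives a line. The last node then receives a nonzero subspace exactly when $a_r=0$.

Set $\theta_0=0$ and $\theta_+=-\sum_{k=1}^{q-1}\theta_k$, and choose $\theta_-$ so that $\theta(W)=0$. The minimum is 0 in the empty and full states. In the middle state it is $-1$ if $a_r=0$, and 0 otherwise. Thus
$$a_r=0\iff\theta(U)<0\text{ for some subrepresentation }U.\tag{11}$$

### Step 2: Brascamp–Lieb data

A datum consists of surjective maps $L_j$ defined on a space $W$, and exponents $p_j\ge0$. By [BCCT], it is feasible if and only if
$$\dim U\le\sum_jp_j\dim L_jU$$
for all subspaces $U$, with equality for $U=W$.

Take $W=\bigoplus W_k$, of dimension $w$, and write $U_k=\operatorname{pr}_kU$. For an arrow $a:W_i\to W_j$, let $L_a=a\operatorname{pr}_i+\operatorname{pr}_j$. Define
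$$\rho(U)=\sum_k\theta_k\dim U_k+Q_1\sum_{a:i\to j}(\dim L_aU-\dim U_j)+Q_2\Big(\sum_k\dim U_k-\dim U\Big).$$
Here $Q_1>w\sum|\theta_k|$ and $Q_2>(1+\#\text{arrows})\,wQ_1$ are integers of polynomial bit length.

If $U\ne\bigoplus U_k$, the last term forces $\rho(U)>0$. If $U=\bigoplus U_k$, then $L_aU=aU_i+U_j$. The middle term then forces $\rho(U)>0$ unless $U$ is a subrepresentation, in which case $\rho(U)=\theta(U)$. In particular $\rho(W)=0$.

Collecting terms gives
$$\rho(U)=\sum_jc_j\dim L_jU-Q_2\dim U,$$
where the $L_j$ run over the surjections $\operatorname{pr}_k$ and $L_a$, and all $c_j$ are positive integers. By (11), the datum with $p_j=c_j/Q_2$ is infeasible exactly when $a_r=0$. This proves part 1.

### Step 3: null cones

Let $d_j$ be the rank of $L_j$. Let $G_0=\mathrm{GL}_w\times\prod\mathrm{GL}_{d_j}$ act on tuples $L=(L_j)$ by $L_j\mapsto g_jL_jg^{-1}$, and put
$$\chi=\det(g)^{-Q_2}\prod_j\det(g_j)^{c_j}.$$
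By King's criterion [K], the subspace condition of Step 2 holds exactly when some polynomial semi-invariant of weight $\chi^k$, with $k\ge1$, is nonzero at $L$.

Using binary expansion, write $\chi=\prod_{l=0}^h\chi_l^{2^l}$, where each $\chi_l$ has determinant exponents in $\{0,\pm1\}$. Adjoin a torus with coordinates $t_1,\dots,t_h$, and put $t_0=t_{h+1}=1$. Adjoin variables $z_0,\dots,z_h$, with $z_l$ transforming by $\chi_l^{-1}t_l^{-1}t_{l+1}^2$.

A monomial $\prod z_l^{e_l}$ is invariant under the new torus exactly when $e_l=2^le_0$ for all $l$. So the invariants of the enlarged group are spanned by the products
$$F(L)\prod_lz_l^{2^lk},$$
where $k\ge0$ and $F$ is a semi-invariant of weight $\chi^k$. For $k=0$, invariance under the scalars of $\mathrm{GL}_w$ forces $F$ to be constant.

Hence $(L,1,\dots,1)$ lies in the null cone exactly when $a_r=0$. The representation has polynomial dimension and the stated weights. This proves part 2.

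### Step 4: Borel orbit closures

Order the maps so that the $p_j$ are nonincreasing, and let $\iota_j$ include $\mathbb C^{d_j}$ in $\bigoplus_i\mathbb C^{d_i}$. Regard $v=(\iota_jL_j)_j$ as a tensor, with $j$ indexing the zeroth factor. Let λ be uniform on the factor of dimension $w$. On the other factor, let it have the value $p_j/w$ with multiplicity $d_j$.

By (1) and Lemma 1, $\lambda\in\Delta(\overline{B[v]})$ if and only if
$$\inf_{b=ue^{\xi/2}}\|bv\|^2e^{-\lambda(\xi)}>0.$$
Deleting the off-diagonal blocks of the component of $b$ acting on $\bigoplus_i\mathbb C^{d_i}$ preserves ξ and cannot increase $\|bv\|$. By the Iwasawa decomposition of $G_0$, the infimum therefore equals
$$\inf_{g\in G_0}\|gL\|^2\,|\chi(g)|^{-2/(Q_2w)}.$$

A semi-invariant of weight $\chi^k$ has degree $kQ_2w$. If one is nonzero at $L$, this infimum is positive. Conversely, suppose $U$ violates the subspace condition. Scale $U$ and all the spaces $L_jU$ by $s$, fixing complements, and let $s\to\infty$. Then $gL$ stays bounded after inverting $g$, while $|\chi(g^{-1})|=s^{-\rho(U)}\to\infty$. So the infimum is zero.

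Thus $\lambda\notin\Delta(\overline{B[v]})$ exactly when $a_r=0$. This proves part 3. ∎
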